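\documentclass{amsart}
\usepackage{amssymb,amsmath,esint,enumerate}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
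\newcommand{\one}{\mathbf 1}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\esup}{ess\,sup}

\begin{document}

\title[Kato estimate and Dirichlet problem for SPDEs]{The Kato estimate and the $L^p$ Dirichlet problem for rough stochastic parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study divergence form SPDEs with gradient noise whose coefficients are random, bounded and measurable, and satisfy the stochastic parabolicity condition. For systems we prove Kato's square root estimate $\|\nabla u\|_2\lesssim\|\cH^{1/2}u\|_2$ for the stochastic parabolic operator $\cH$, and we show that it can fail for $\cH^*$. For scalar equations above a Lipschitz graph, with coefficients independent of the transversal variable, we prove that the Dirichlet problem is uniquely solvable for adapted $L^p$ boundary data when $p$ is large, with nontangential maximal estimates and nontangential convergence. Bounded solutions satisfy a Carleson measure estimate. No smoothness, smallness or commutation condition is imposed on the noise. The proofs rest on a coarse-graining theorem which uses only local solutions of the forward equation.
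\end{abstract}

\keywords{stochastic PDEs, gradient noise, measurable coefficients, Kato square root problem, Dirichlet problem, Carleson measures}
\subjclass[2020]{Primary: 60H15, Secondary: 35K20, 42B37, 47A60}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On $\R^d$, or on the domain above a Lipschitz graph, we consider the It\^o equation
\begin{equation}\label{eq:intro}
\left\{\begin{aligned}
du-\Div(a\nabla u)\,dt&=f\,dt+b\nabla u\,dW(t),\\
u(0)&=0,
\end{aligned}\right.
\end{equation}
driven by a cylindrical Brownian motion $W$. The coefficients depend on $(t,\omega,x)$. They are bounded, progressively measurable, and stochastically parabolic: $a\xi\cdot\xi-\frac12|b\xi|^2\ge\kappa|\xi|^2$. These are the hypotheses of the variational theory. We ask whether they also suffice for two central results of the deterministic theory of rough coefficients, the {\em Kato square root estimate} and the solvability of the {\em Dirichlet problem with $L^p$ data}. Both are scale invariant endpoint results, and neither follows from the energy inequality.

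\subsection{The deterministic theory}
Kato's conjecture for elliptic operators was proved by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT}. The parabolic version, with coefficients measurable in space and time, is due to Auscher, Egert and Nystr\"om \cite{AEN20}. See \cite{AtEN} for a second proof and \cite{BEK,Nys} for recent developments.

The $L^p$ Dirichlet problem in Lipschitz domains was solved by Dahlberg \cite{Dah} for the Laplacian and by Fabes and Salsa \cite{FS} for the heat equation. For measurable coefficients some condition in the direction transversal to the boundary is necessary \cite{CFK}. The basic one is independence of the transversal variable. Under this condition the elliptic problem was solved by Jerison and Kenig \cite{JK} for symmetric coefficients, and by Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP} for all real coefficients. In the latter case $p$ has to be large \cite{KKPT}. The parabolic theorem was proved in \cite{AEN18}, and the regularity problem is treated in \cite{DPU}. Both \cite{HKMP} and \cite{AEN18} use the Kato estimate for the tangential operator and for its adjoint.

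\subsection{SPDEs with rough coefficients or rough domains}
Our starting point is the work of Portal and Veraar \cite{PV}. They prove stochastic maximal regularity for coefficients that are measurable in $(t,\omega)$. In \cite[Section 6]{PV} they propose to reach coefficients that are also measurable in $x$ by the harmonic analysis behind results such as \cite{HKMP}. For the Cauchy problem with $b=0$ this was carried out by Auscher and Portal \cite{AP}. For measurable $b$, local bounds and a weak Harnack inequality are due to Dareiotis and Gerencs\'er \cite{DG}. See \cite{ASV} for H\"older estimates when $b$ is smooth.

The theory of SPDEs on domains is mostly concerned with zero or regular boundary values. It began with Krylov's weighted Sobolev spaces \cite{Kry94}. Non-smooth domains are treated in \cite{CKLL,Kim}, boundary H\"older continuity in \cite{Ger,Kry03}, and Schauder estimates in \cite{Du}. We know of no earlier Kato estimate, and of no analogue of Dahlberg's theorem, in the presence of gradient noise.

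\subsection{The role of adaptedness}
In \cite[Sections 3.3 and 3.5]{PV} the stochastic problem is reduced to a pathwise one, provided the gradient noise is absent or generates commuting groups. There is no such reduction for measurable $b$. On a domain it is of little help even for constant $b$. On a half-line, for example, it leads to a heat equation whose lateral boundary is a Brownian path, and caloric measure can be singular already for $\frac12$-H\"older boundaries \cite{KW}. Our estimates are not pathwise, and they use that the data are adapted.

Adaptedness also breaks the symmetry between an equation and its adjoint, which is now a backward SPDE. We show that the Kato estimate is false for the adjoint. Thus a basic ingredient of \cite{HKMP,AEN18} is not available.

\subsection{New results}
Write $\cH u=f$ if $u$ solves \eqref{eq:intro} on $\R^d$. Then $\cH$ is maximal accretive on the adapted processes in $L^2(\Omega\times\R_+\times\R^d)$. We prove the following.
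\begin{itemize}
\item For arbitrary systems, $\|\nabla u\|_2\lesssim\|\cH^{1/2}u\|_2$ (Theorem \ref{thm:kato}). This can fail for $\cH^*$, even if $d=1$, $a=1$, and $b$ is continuous and deterministic (Proposition \ref{prop:counter}).
\item Let $D$ be a Lipschitz graph domain, and consider a scalar equation with $f=0$ whose coefficients do not depend on $x_d$. For large $p$ and every adapted $h\in L^p(\Omega\times\R_+\times\partial D)$ there is a unique solution which converges to $h$ nontangentially and whose nontangential maximal function $\cN u$ is in $L^p$. It satisfies
\[\E\|\cN u\|_{p}^p+\E\iint|u|^{p-2}|\nabla u|^2\,{\rm dist}(x,\partial D)\,dx\,dt\lesssim\E\|h\|_p^p\]
(Theorem \ref{thm:dirichlet}). Bounded solutions satisfy a Carleson measure estimate (Theorem \ref{thm:cme}).
\end{itemize}
For $b=0$ these statements reduce to results of \cite{AEN20} and \cite{AEN18}, of which we obtain new proofs. Formally, if $\Gamma(t,s)$ is the evolution family of \eqref{eq:intro}, the Kato estimate says that the kernel $(t-s)^{-1/2}\nabla\Gamma(t,s)$ defines a bounded singular integral on $L^2$. It is an integrated counterpart of the bound on $(t-s)^{1/2}\nabla\Gamma(t,s)$ discussed in \cite[Remark 6.3]{PV}.

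The common tool is Theorem \ref{thm:cg}. It says that an $L^2$ vector field, when tested against gradients of local solutions, acts like a constant on most cubes, with square summable errors. The proof combines two increasing families of orthogonal projections. One projects onto gradients of local solutions. The other averages over a cube and conditions on its initial time. The idea of using monotonicity of spaces of local solutions comes from the subadditive quantities of quantitative homogenization \cite{ABM,AKM}. The test functions play the same role as in the local $T(b)$ argument of \cite{AHLMT}, and averaging over grids goes back to \cite{GJ}. Other borrowed ideas are credited where they occur.

\subsection{What is not covered}
The Kato estimate is one-sided: we do not identify the domain of $\cH^{1/2}$ when $b\neq0$. For the Dirichlet problem we treat only real scalar equations, and we do not determine the optimal range of $p$.

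\subsubsection*{Notation}
Unless stated otherwise, $C$ and the constants implicit in $\lesssim$ and $\eqsim$ depend only on $d,N,\kappa,K$ from Assumption \ref{ass:main}. Further dependence is shown by subscripts.

\section{Preliminaries}

\subsection{Measurability and cubes}
Let $(\Omega,\F,\P)$ be a probability space with $L^2(\Omega)$ separable, let $(\F_t)_{t\geq0}$ satisfy the usual conditions, and let $W$ be a cylindrical $(\F_t)$-Brownian motion on $\ell^2$. Put $\F_t=\F_0$ for $t<0$. For $S\subseteq\R^{1+d}$ we write $L^p(S)$ for the {\em progressively measurable} elements of $L^p(\Omega\times S)$. The norm, which includes the expectation, is $\|\cdot\|_{p,S}$. We omit $p$ if $p=2$, and $S$ if it is clear.

A {\em cube} of generation $k\in\mathbb Z$ is any translate $Q=I\times B$ of $Q_k=(0,\ell_k^2)\times(0,\ell_k)^d$, where $\ell(Q)=\ell_k=3^{-k}$. It splits into $3^{d+2}$ children of generation $k+1$. The central child is $Q^\circ$. The descendants of $P$ that lie $j$ generations below it form the set $\D_j(P)$, and $\D(P)=\bigcup_{j\ge0}\D_j(P)$. We put
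\[t_Q=\inf I,\qquad \F_Q=\F_{t_Q},\qquad E_QG=\E\Big[\fint_QG\,\Big|\,\F_Q\Big].\]
Thus $E_Q$ is the orthogonal projection of $L^2(Q)$ onto the $\F_Q$-measurable constants.

For a function $\Phi$ of cubes let $\int\Phi\,d_kQ=|Q_k|^{-1}\int_{\R^{1+d}}\Phi(\xi+Q_k)\,d\xi$, and let $dQ=\sum_kd_kQ$. Then
\begin{equation}\label{eq:avg}
\int\one_Q\,d_kQ=1,\qquad\int\sum_{Q\in\D_j(P)}\Phi(Q)\,d_kP=\int\Phi\,d_{k+j}Q.
\end{equation}
Summing over $j$ and letting $k\to-\infty$, we get for $\Phi\geq0$ and a finite measure $\nu$:
\begin{equation}\label{eq:avg2}
\text{if }\sum_{Q\in\D(P)}\Phi(Q)\le\nu(P)\text{ for all }P,\text{ then }\int\Phi\,dQ\le\nu(\R^{1+d}).
\end{equation}

\subsection{Solutions}
Let $\V=\R^{N\times d}$. Complex systems are included by separating real and imaginary parts. The following is assumed throughout.

\begin{assumption}\label{ass:main}
The functions $a$ and $b$ on $\R_+\times\Omega\times\R^d$ are progressively measurable, and their values are linear maps $\V\to\V$ and $\V\to\ell^2(\R^N)$ respectively. There are $0<\kappa\le1\le K$ such that $|a|,|b|\le K$ and
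\[\fe(\xi):=a\xi\cdot\xi-\tfrac12|b\xi|^2\ge\kappa|\xi|^2,\qquad\xi\in\V.\]
For $t<0$ we set $a={\rm Id}$ and $b=0$.
\end{assumption}

Let $u,\nabla u\in L^2_{\rm loc}(I\times O)$ and $f\in L^1_{\rm loc}(I\times O)$. We write $\cL u=f$ if for all $\varphi\in C_c^\infty(O)$ the process $\int u\varphi\,dx$ has a continuous version with
\[d\int u\varphi\,dx=\int(f\varphi-a\nabla u\cdot\nabla\varphi)\,dx\,dt+\int\varphi\,b\nabla u\,dx\,dW.\]
If $f=0$ we call $u$ a {\em solution}. The hypotheses are invariant under parabolic scaling, so local estimates need only be proved on cubes of side one.

We use the following part of the variational theory (see \cite{KR,LR}). Let $O$ be an open set or a torus, $I$ a bounded interval, and $f,F,G\in L^2(I\times O)$. Then
\begin{equation}\label{eq:var}
du=\big(\Div(a\nabla u+F)+f\big)dt+(b\nabla u+G)\,dW,\qquad u(\inf I)=0,
\end{equation}
has a unique adapted solution in $L^2(\Omega;L^2(I;H^1_0(O))\cap C(\overline I;L^2(O)))$. It\^o's formula holds for $\int|u|^2dx$, and it gives
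\begin{equation}\label{eq:energy}
\|\nabla u\|\lesssim|I|^{1/2}\|f\|+\|F\|+\|G\|.
\end{equation}
If $N=1$ and $\beta\in C^2(\R)$ has bounded second derivative, then mollification in $x$ and It\^o's formula give the chain rule
\begin{equation}\label{eq:chain}
\cL\beta(u)=\beta'(u)\cL u-\beta''(u)\,\fe(\nabla u),
\end{equation}
provided that $\cL u\in L^2_{\rm loc}$ or that $\beta'$ is bounded. In particular, the weak maximum principle holds.

\subsection{Local estimates}
In the next two lemmas $Q=I\times B$ is a cube of side $\ell$, $z,\nabla z\in L^2(Q)$, and $\cL z=f\in L^1(Q)$.

\begin{lemma}[Poincar\'e inequality]\label{lem:poincare}
There is an adapted process $m=m(t)$ with absolutely continuous paths such that $\|z-m\|_Q\lesssim\ell\|\nabla z\|_Q$ and $\|m'\|_{1,Q}\lesssim\|f\|_{1,Q}$. If $f=0$, or if $N=1$ and $0\le z\le1$, then
\begin{equation}\label{eq:poincare}
\|z-E_Qz\|_Q^2\lesssim\ell^2\big(\|\nabla z\|_Q^2+\|f\|_{1,Q}\big).
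\end{equation}
\end{lemma}
\begin{proof}
Let $\ell=1$, and fix $0\le\varphi\in C_c^\infty(B)$ with integral one. Put $n(t)=\int z\varphi\,dx$ and $m(t)=n(t_Q)+\int_{t_Q}^t\int f\varphi$. Then $\|z-n\|\lesssim\|\nabla z\|$ by the Poincar\'e inequality in $B$, and $\|n-m\|\lesssim\|\nabla z\|$ by the equation and the It\^o isometry. Next, $\|z-E_Qz\|\le\|z-m(t_Q)\|$. If $f=0$, then $m$ is constant. If $0\le z\le1$, then $|z-m(t_Q)|\leq 1$, and so $|z-m(t_Q)|^2\le2|z-m|^2+2|m-m(t_Q)|$.
\end{proof}

The proof of the next lemma contains a stochastic version of the gradient estimate of Boccardo and Gallou\"et \cite{BG} for $L^1$ data.

\begin{lemma}\label{lem:split}
Let $N=1$. There is a solution $z_1$ on $Q^\circ$ such that
\[\|\nabla z_1\|_{Q^\circ}\lesssim\|\nabla z\|_Q,\qquad\|\nabla z-\nabla z_1\|_{1,Q^\circ}\lesssim\ell\|f\|_{1,Q}.\]
\end{lemma}
\begin{proof}
Let $\ell=1$ and regard $B$ as a torus.

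{\em Step 1.} We claim that if $y,\nabla y\in L^2(Q)$, $y(t_Q)=0$ and $\cL y=g\in L^1(Q)$ on the torus, then $\|\nabla y\|_1\lesssim\|g\|_1$.

First let $0\le g\in L^2$, so that $y\ge0$. Let $\eps>0$, $r=d/(d+1)$, $v=(y+\eps)^{r/2}$ and $X=\int v^2dx$. By \eqref{eq:chain} and the concavity of $s^r$, the drift of $X$ is at least $c\int|\nabla v|^2dx$. The function $X^{1/r}$ is convex in $X$, and $X^{1/r}\le\int(y+\eps)\,dx$. It\^o's formula and localization therefore give
\[\E\int_IX^{1/d}\int|\nabla v|^2dx\,dt+\sup_t\E X^{1/r}\lesssim\eps+\|g\|_1.\]
Since $y+\eps=v^{2+2/d}$, the Gagliardo--Nirenberg inequality gives
\[\int|\nabla y|\,dx\lesssim\|\nabla v\|_{L^2(B)}\|v\|_{L^{2+4/d}(B)}^{1+2/d}\lesssim X^{1/d}\Big(\int|\nabla v|^2dx+X\Big).\]
Integrate and let $\eps\to0$. By linearity the claim holds for all $g\in L^2$.

In general, let $y_n$ be the solutions for data $g_n\in L^2$ with $g_n\to g$ in $L^1$. The chain rule for $\beta(s)=(\eps+s^2)^{1/2}$ shows that $\|y-y_n\|_1\le\|g-g_n\|_1$. As $(\nabla y_n)$ is Cauchy in $L^1$, the claim follows.

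{\em Step 2.} Take $m$ from Lemma \ref{lem:poincare} and $\chi\in C_c^\infty(Q)$ with $\chi=1$ on $Q^\circ$. Put $\tilde z=z-m$. Then $\chi\tilde z$ satisfies \eqref{eq:var} with $F=-\tilde z\,a\nabla\chi$, $G=-\tilde z\,b\nabla\chi$ and source term
\[\tilde z\,\partial_t\chi-a\nabla z\cdot\nabla\chi+\chi(f-m').\]
Let $z_1$ solve the same equation on the torus without the term $\chi(f-m')$. Its data vanish on $Q^\circ$, and $\|\nabla z_1\|\lesssim\|\nabla z\|$ by \eqref{eq:energy}. Now apply Step 1 to $\chi\tilde z-z_1$.
\end{proof}

The following local bound is a variant of results in \cite{DG,DGe}. We give the proof because we need it for first moments.

\begin{lemma}\label{lem:sup}
Let $N=1$, let $u$ be a bounded solution on $Q$, let $p\geq2$, and let $\xi,s$ be bounded and $\F_Q$-measurable. Then $Y=(|u-\xi|^p-s)_+$ satisfies $\E\esup_{Q^\circ}Y\lesssim\E\fint_QY$.
\end{lemma}
\begin{proof}
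By approximation it suffices to treat $Y=\one_A\beta(u)$, with $A\in\F_Q$ and $\beta$ smooth, positive and convex. Let $\ell(Q)=1$, and let boxes $Q(\tau)$, $\tau\in[0,1]$, grow linearly from $Q^\circ$ to $Q$. In this proof norms are taken pathwise.

For $q\ge2$, \eqref{eq:chain} gives $\cL Y^q\le-2\kappa|\nabla Y^{q/2}|^2$. Let $\eta$ be a cut-off function between $Q(\tau)$ and $Q(\tau')$. Testing with $\eta^2$ shows that
\[X_t=\int\eta^2Y^q(t)\,dx+c\int_{t_Q}^t\!\int|\nabla(\eta Y^{q/2})|^2\]
is at most a martingale starting at zero plus $X'_t=C\int_{t_Q}^t\int(|\nabla\eta|^2+|\partial_t\eta|)Y^q$. Lenglart's inequality (see \cite{GS}) then gives $\E\sup_t X_t^{1/q}\le c_q\E\sup_t(X_t')^{1/q}$, where $c_q=q^{1/q}(1-1/q)^{-1}$. By the parabolic Sobolev inequality,
\[\E\|Y\|_{L^{q(1+2/d)}(Q(\tau))}\le c_q\big(C(\tau'-\tau)^{-2}\big)^{1/q}\,\E\|Y\|_{L^q(Q(\tau'))}.\]
We iterate from $q=2$. The product of the $c_q$ converges, so for some $n=n(d)$,
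\begin{align*}
\E\|Y\|_{L^\infty(Q(\tau))}&\le C(\tau'-\tau)^{-n}\E\|Y\|_{L^2(Q(\tau'))}\\
&\le\tfrac12\E\|Y\|_{L^\infty(Q(\tau'))}+C(\tau'-\tau)^{-2n}\E\|Y\|_{L^1(Q)}.
\end{align*}
Since $Y$ is bounded, the usual iteration in $\tau$ removes the first term.
\end{proof}

\subsection{Functional calculus}
Let $T$ be injective and maximal accretive on a Hilbert space, complexified if necessary, and let $R_\ell=(1+\ell^2T)^{-1}$. Then $R_\ell\to1$ strongly as $\ell\to0$, $R_\ell\to0$ strongly as $\ell\to\infty$, and
\begin{equation}\label{eq:mcintosh}
\int_0^\infty\|\ell\,T^{1/2}R_\ell f\|^2\,\frac{d\ell}\ell\lesssim\|f\|^2
\end{equation}
with an absolute constant (see \cite{Haa,McI}). The same holds for $T^*$.

\section{Coarse-graining}

\subsection{Gradients of local solutions}
Let $\cS(Q)$ be the set of $G\in L^2(Q;\V)$ such that, on each box $Q'\Subset Q$, $G$ is an $L^2(Q')$-limit of gradients of solutions $u\in L^2(Q')$. This is a closed subspace. It is invariant under multiplication by $\one_A$ for $A\in\F_Q$, and restriction maps it into $\cS(Q')$ for every subcube $Q'$. Let $\Pi_Q$ be the orthogonal projection onto $\cS(Q)$.

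If $Q^n\to Q$ and $G_n\in\cS(Q^n)$, extended by zero, converge weakly to $G$, then $G\in\cS(Q)$. Hence $Q\mapsto\|\Pi_QF\|$ is upper semicontinuous. By polarization and separability, $Q\mapsto\Pi_QF$ is strongly measurable. We choose jointly measurable versions of all random variables indexed by cubes.

\begin{lemma}\label{lem:test}
For each $e\in\V$ there is a $G_e\in\cS(Q)$ with
\[E_QG_e=e,\qquad E_Q|G_e|^2\lesssim|e|^2,\qquad E_Q(aG_e\cdot e)\ge\kappa|e|^2.\]
Moreover, $\|c\|_Q\lesssim\|\Pi_Qc\|_Q$ for all $c\in L^2(\Omega,\F_Q;\V)$.
\end{lemma}
\begin{proof}
Let $\phi$ solve \eqref{eq:var} on $Q$ with Dirichlet conditions, $F=ae$, $G=be$ and $f=0$. Then $ex+\phi$ is a solution, and $G_e=e+\nabla\phi$ has mean $e$. The second bound follows by applying \eqref{eq:energy} to $\one_A\phi$, $A\in\F_Q$. The It\^o formula for $\one_A\int|\phi|^2dx$ gives
\[0\le E_Q\big(\tfrac12|bG_e|^2-aG_e\cdot\nabla\phi\big)=E_Q\big(aG_e\cdot e-\fe(G_e)\big),\]
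which implies the third. Finally, expand $c=\sum c^ie_i$ in an orthonormal basis and put $G=\sum c^iG_{e_i}\in\cS(Q)$. Then $\|c\|^2=\lb c,G\rb=\lb\Pi_Qc,G\rb\lesssim\|\Pi_Qc\|\|c\|$.
\end{proof}

The next lemma combines a Caccioppoli inequality with a multiscale Poincar\'e inequality, as is done for deterministic equations in \cite{ABM,AKM}.

\begin{lemma}\label{lem:cacc}
Let $E_j=\sum_{Q'\in\D_j(Q)}\one_{Q'}E_{Q'}$. For all $G\in\cS(Q)$,
\[\|G\|_{Q^\circ}\lesssim\sum_{j\ge1}3^{-j}\|E_jG\|_Q.\]
\end{lemma}
\begin{proof}
Let $Q=(0,1)^{1+d}$. For $i\ge1$ put $B_i=(3^{-i},1-3^{-i})^d$ and $S_i=(9^{-i},1-9^{-i})\times B_i$. We claim that for $j>i$,
\begin{equation}\label{eq:caccstep}
\|G\|_{S_i}\le C3^{i-j}\|G\|_{S_{i+1}}+C3^i\|E_jG\|_Q.
\end{equation}
Given this, take $j=i+j_0$ with $C3^{-j_0}\le1/9$ and iterate in $i$. Since $Q^\circ\subseteq S_1$, the lemma follows.

To prove \eqref{eq:caccstep} we may assume that $G=\nabla u$ for a solution $u$ on $S_{i+1}$. Let $\eta$ be a cut-off function between $B_i$ and $B_{i+1}$, and put $m(t)=\int\eta^2u/\int\eta^2$. Apply It\^o's formula to
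\[\int\eta^2|u-m|^2dx=\int\eta^2|u|^2dx-|m|^2\int\eta^2dx.\]
The quadratic variation of $m$ enters with a negative sign, so the drift is at most
\[\int\big(\eta^2|b\nabla u|^2-2a\nabla u\cdot\nabla(\eta^2(u-m))\big)\le\int\big(C|\nabla\eta|^2|u-m|^2-\kappa\eta^2|\nabla u|^2\big).\]
With a cut-off in time we obtain $\|G\|_{S_i}\lesssim3^i\|u-\bar u\|_{S_{i+1}}$, where the bar denotes the mean over $B_{i+1}$ at fixed time.

From now on norms are over $S_{i+1}$, which is a union of cubes in $\D_j(Q)$. Write $E_j=A_jT_j$. Here $A_j$ averages in space, while $T_j$ averages over each time interval of length $9^{-j}$ and conditions on its left endpoint. Let $v=T_ju$. By \eqref{eq:poincare},
\[\|u-v\|\le\|u-E_ju\|\lesssim3^{-j}\|G\|.\]
By Bogovski\u\i's theorem \cite{Bog}, $v-\bar v=\Div\Psi$ with $\Psi(t,\omega)\in H^1_0(B_{i+1})$ and $\|\Psi\|+\|\nabla\Psi\|\lesssim\|v-\bar v\|$. Since $\nabla v=T_jG$,
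\[\|v-\bar v\|^2=-\lb T_jG,\Psi-A_j\Psi\rb-\lb E_jG,\Psi\rb\lesssim\big(3^{-j}\|G\|+\|E_jG\|\big)\|v-\bar v\|.\]
As $\|u-\bar u\|\le\|u-v\|+\|v-\bar v\|$, this proves \eqref{eq:caccstep}.
\end{proof}

\subsection{The coarse-graining theorem}
Let $F\in L^2(Q;\V)$. By Lemma \ref{lem:test} there is a unique $c_Q\in L^2(\Omega,\F_Q;\V)$ which minimizes $\|\Pi_Q(F-c_Q)\|_Q$. We put $r_Q=\Pi_Q(F-c_Q)$. Minimality means that $E_Qr_Q=0$, and by definition
\[\lb F,G\rb_Q=\lb c_Q,G\rb_Q+\lb r_Q,G\rb_Q,\qquad G\in\cS(Q).\]
For $A\in\F_Q$ we have $\|\one_Ac_Q\|^2\lesssim\lb\one_Ac_Q,\Pi_Qc_Q\rb=\lb\one_Ac_Q,E_Q\Pi_QF\rb$. Therefore
\begin{equation}\label{eq:cbound}
|c_Q|\lesssim|E_Q\Pi_QF|\le(E_Q|F|^2)^{1/2}\quad\text{almost surely}.
\end{equation}

\begin{theorem}\label{thm:cg}
For every cube $P$ and every $F\in L^2(P;\V)$,
\[\sum_{Q\in\D(P)}\Big(\|r_{Q^\circ}\|_{Q^\circ}^2+\sum_{Q'\in\D_1(Q)}\|c_{Q'}-c_Q\|_{Q'}^2\Big)\lesssim\|F\|_P^2.\]
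\end{theorem}
\begin{proof}
Let $E_k,\Pi_k,c_k,r_k$ be obtained by patching together $E_Q,\Pi_Q,c_Q,r_Q$ over $Q\in\D_k(P)$. Then $E_k$ is the conditional expectation on $\Omega\times P$ with respect to
\[\G_k=\sigma\{A\times Q:Q\in\D_k(P),\ A\in\F_Q\}.\]
No child starts before its parent, so $(\G_k)$ is a filtration. The projections $\Pi_k$ increase with $k$, and $\Pi_j$ commutes with bounded $\G_k$-measurable scalars if $j\ge k$. The differences $\Delta_k=\Pi_{k+1}-\Pi_k$ are mutually orthogonal projections.

{\em Step 1: A Carleson sequence.}
Let $(e_i)$ be an orthonormal basis of $\V$, and put $\alpha_k^2=\sum_iE_k|\Delta_ke_i|^2$. For $S\in\G_k$,
\[\sum_{j\ge k}\|\one_S\alpha_j\|^2=\sum_i\sum_{j\ge k}\|\Delta_j(\one_Se_i)\|^2\le Nd\,\|\one_S\|^2.\]
Let $(f_k)$ be adapted to $(\G_k)$. Stopping at the first $k$ with $|f_k|^2>s$ and integrating in $s$ gives Carleson's inequality
\begin{equation}\label{eq:carlemb}
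\sum_k\|\alpha_kf_k\|^2\le Nd\,\big\|\sup_k|f_k|\big\|^2.
\end{equation}

{\em Step 2: A maximal estimate.}
Put $\sigma_k^2=E_k|\Delta_kF|^2$, so that $\sum_k\|\sigma_k\|^2\le\|F\|^2$. Testing with sets in $\G_k$ shows that $e_i\cdot E_k\Delta_kF=E_k(\Delta_ke_i\cdot\Delta_kF)$. Hence $|E_k\Delta_kF|\le\alpha_k\sigma_k$. Let $\Sigma=\sum_k\alpha_k\sigma_k$. For $\phi\geq0$, \eqref{eq:carlemb} and Doob's inequality give
\[\lb\Sigma,\phi\rb=\sum_k\lb\sigma_k,\alpha_kE_k\phi\rb\lesssim\|F\|\|\phi\|,\]
so $\|\Sigma\|\lesssim\|F\|$. For $k\le n$, by \eqref{eq:cbound},
\[|c_k|\lesssim|E_k\Pi_kF|=\Big|E_k\Big(\Pi_nF-\sum_{j=k}^{n-1}E_j\Delta_jF\Big)\Big|\le E_k(|\Pi_nF|+\Sigma).\]
Doob's inequality, with $n\to\infty$, yields $\|\sup_k|c_k|\|\lesssim\|F\|$. Since $\Delta_kc_k=\sum_ic_k^i\Delta_ke_i$, we have $\|\Delta_kc_k\|\le\|\alpha_kc_k\|$. Thus \eqref{eq:carlemb} implies
\begin{equation}\label{eq:step2}
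\sum_k\|\Delta_k(F-c_k)\|^2\lesssim\|F\|^2.
\end{equation}

{\em Step 3: Increments.}
We decompose $\Pi_{k+1}(F-c_k)$ in two ways:
\begin{equation}\label{eq:twoways}
r_k+\Delta_k(F-c_k)=r_{k+1}+\Pi_{k+1}(c_{k+1}-c_k).
\end{equation}
Both sums are orthogonal, the second because $E_{k+1}r_{k+1}=0$. Take squared norms and sum over $k$. The terms $\|r_k\|^2$ telescope, and $\|r_0\|\le\|F\|$. By \eqref{eq:step2} and Lemma \ref{lem:test}, $\sum_k\|c_{k+1}-c_k\|^2\lesssim\|F\|^2$. Returning to \eqref{eq:twoways}, we also get
\begin{equation}\label{eq:rincr}
\sum_k\|r_{k+1}-r_k\|^2\lesssim\|F\|^2.
\end{equation}

{\em Step 4: Remainders.}
Let $Q\in\D_k(P)$. Since $E_{k+j}r_k=E_{k+j}(r_k-r_{k+j})$, Lemma \ref{lem:cacc} gives
\[\|r_{Q^\circ}\|_{Q^\circ}\le\|r_k\|_{Q^\circ}+\|r_{k+1}-r_k\|_Q\lesssim\sum_{j\ge0}3^{-j}\|r_{k+j+1}-r_{k+j}\|_Q.\]
Square, sum over $Q$ and $k$, and use \eqref{eq:rincr}.
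\end{proof}

For $F\in L^2_{\rm loc}(\R^{1+d};\V)$ we define the {\em coarse-grained field}
\[\cA_kF=\int\one_Qc_Q\,d_kQ.\]
It is adapted, because a cube containing $(t,x)$ starts before $t$.

\begin{corollary}\label{cor:cg}
Let $F\in L^2(\R^{1+d};\V)$ and
\[\theta_k^2=\int\Big(\|r_Q\|_Q^2+\sum_{Q'\in\D_1(Q)}\|c_{Q'}-c_Q\|_{Q'}^2\Big)d_kQ.\]
Then $\sum_{k\in\mathbb Z}\theta_k^2\lesssim\|F\|^2$, and
\begin{equation}\label{eq:smooth}
\|\cA_kF-\cA_{k-1}F\|+\ell_k\|\nabla\cA_kF\|+\ell_k^2\|\partial_t\cA_kF\|\lesssim\theta_{k-1}.
\end{equation}
If $\nabla u$ and $\cL u$ belong to $L^2(\R^{1+d})$, then
\begin{equation}\label{eq:fluxL2}
|\lb F-\cA_kF,\nabla u\rb|\lesssim\big(\|\nabla u\|+\ell_k\|\cL u\|\big)\sum_{j\ge0}3^{-j}\theta_{k+j}.
\end{equation}
\end{corollary}
\begin{proof}
The first assertion follows from Theorem \ref{thm:cg} and \eqref{eq:avg2}, since $\int\Phi(Q^\circ)\,dQ=3^{-d-2}\int\Phi\,dQ$. The first term in \eqref{eq:smooth} is bounded by \eqref{eq:avg} and Jensen's inequality.

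Next, $\cA_kF$ is the convolution of $\xi\mapsto c_{\xi+Q_k}$ with $|Q_k|^{-1}\one_{Q_k}$. Hence $\ell_k\partial_i\cA_kF$ and $\ell_k^2\partial_t\cA_kF$ are averages, over a face of $Q_k$, of differences $c_Q-c_{\tilde Q}$ for cubes of generation $k$ with a common face. Two such cubes are children of one cube of generation $k-1$, which we place in a fixed position relative to them. Minkowski's inequality now gives \eqref{eq:smooth}.

For \eqref{eq:fluxL2}, let $P$ have generation $k$ and use the notation of the previous proof. On each $Q\in\D_j(P)$, subtract from $u$ the Dirichlet solution of \eqref{eq:var} with source $\cL u$. What remains is a solution, so \eqref{eq:energy} gives $\|(1-\Pi_j)\nabla u\|_P\lesssim3^{-j}\ell_k\|\cL u\|_P$. Expand $\nabla u=\Pi_0\nabla u+\sum_j\Delta_j\nabla u$ and use $\Pi_j(F-c_0)=r_j+\Pi_j(c_j-c_0)$. We obtain
\[|\lb F-c_P,\nabla u\rb_P|\lesssim\big(\|\nabla u\|_P+\ell_k\|\cL u\|_P\big)\sum_{j\ge0}3^{-j}\big(\|r_j\|_P+\|c_{j+1}-c_j\|_P\big).\]
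Integrate against $d_kP$, using the Cauchy--Schwarz inequality and \eqref{eq:avg}.
\end{proof}

\section{The Kato estimate for parabolic systems of SPDEs}

Let $\mathbb H=L^2(\R_+\times\R^d;\R^N)$, and extend its elements by zero to $t<0$. Let $D(\cH)$ consist of all $u\in\mathbb H$ such that $\nabla u\in L^2$ and $\cL u=f$ on $\R^{1+d}$ for some $f\in\mathbb H$. Put $\cH u=f$. This is the operator associated with \eqref{eq:intro}. It\^o's formula gives
\begin{equation}\label{eq:accretive}
\lb\cH u,u\rb\ge\kappa\|\nabla u\|^2.
\end{equation}
The variational theory and the energy identity show that $1+\cH$ is onto. Thus $\cH$ is injective and maximal accretive. Let $R_\ell=(1+\ell^2\cH)^{-1}$.

\begin{theorem}\label{thm:kato}
Suppose Assumption \ref{ass:main} holds. Then every $u\in D(\cH^{1/2})$ has a square integrable gradient, and
\[\E\int_0^\infty\!\!\int_{\R^d}|\nabla u|^2\,dx\,dt\le C\,\E\int_0^\infty\!\!\int_{\R^d}|\cH^{1/2}u|^2\,dx\,dt,\]
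where $C$ depends only on $d,N,\kappa$ and $K$.
\end{theorem}
\begin{proof}
Put $\Theta_\ell=\ell\nabla R_\ell$. Let $f\in\mathbb H$, $\ell\in[\ell_{k+1},\ell_k]$ and $v=\ell R_\ell f$. By \eqref{eq:accretive},
\[\ell^{-1}\|v\|+\|\nabla v\|+\ell\|\cL v\|\lesssim\|f\|.\]
For $F\in L^2(\R_+\times\R^d;\V)$, Corollary \ref{cor:cg} gives
\[|\lb F,\nabla v\rb|\le|\lb F-\cA_kF,\nabla v\rb|+|\lb\Div\cA_kF,v\rb|\lesssim\|f\|\sum_{j\ge-1}3^{-j}\theta_{k+j}.\]
Taking the supremum over $f$ and summing over $k$, we get the quadratic estimate
\begin{equation}\label{eq:quadratic}
\int_0^\infty\|\Theta_\ell^*F\|^2\,\frac{d\ell}\ell\lesssim\|F\|^2.
\end{equation}
Now let $u\in D(\cH^{1/2})$ and $f_\ell=\ell\cH R_\ell u=\ell\cH^{1/2}R_\ell\cH^{1/2}u$. Differentiating $R_\ell$ in $\ell$ gives
\[\nabla(R_\eps u-R_{1/\eps}u)=2\int_\eps^{1/\eps}\Theta_\ell f_\ell\,\frac{d\ell}\ell.\]
By duality, \eqref{eq:quadratic} and \eqref{eq:mcintosh}, the norm of the right-hand side is at most $C\|\cH^{1/2}u\|$. Since $R_\eps u-R_{1/\eps}u\to u$ as $\eps\to0$, the theorem follows.
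\end{proof}

For deterministic equations the adjoint is an operator of the same type with time reversed. With gradient noise the situation is different.

\begin{proposition}\label{prop:counter}
Let $d=N=1$, let $W$ be a scalar Brownian motion, and let
\[a=1,\qquad b(x)=\sum_{j\ge1}2^{-j}\cos(n_jx),\qquad n_j=2^{8^j}.\]
Then Assumption \ref{ass:main} holds, but there is no $C$ such that $\|\partial_xv\|\le C\|(\cH^*)^{1/2}v\|$ for all $v\in D(\cH^*)$.
\end{proposition}
\begin{proof}
Since $|b|\le1$, we can take $\kappa=\frac12$. Suppose the estimate holds, and apply it to $v=\int_\eps^{1/\eps}\ell R_\ell^*f_\ell\,d\ell/\ell$. The dual form of \eqref{eq:mcintosh} gives $\|\partial_xv\|^2\lesssim\int\|f_\ell\|^2d\ell/\ell$. By duality, whenever $F,\partial_xF\in\mathbb H$,
\begin{equation}\label{eq:false}
\int_0^\infty\|\ell R_\ell\partial_xF\|^2\,\frac{d\ell}\ell\lesssim\|F\|^2.
\end{equation}
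Fix a real nonzero $\phi(t,x)=\phi_1(t)\phi_2(x)$ with $\phi_1\in C_c^\infty(0,\infty)$ and $\widehat\phi_2\in C_c^\infty(-1,1)$. Let $F=\phi\cos(n_jx)$, $n_j^{-1/2}\le\ell\le1$, and $u=\ell^2R_\ell\partial_xF$. The mean $\bar u=\E u$ solves $(\partial_t+\ell^{-2}-\partial_x^2)\bar u=\partial_xF$. The Fourier transform in $(t,x)$ shows that $\|\partial_x\bar u+F\|\lesssim_\phi n_j^{-1}$.

Let $\mathsf P$ be the projection onto spatial frequencies in $[-1,1]$. The It\^o isometry and Jensen's inequality give
\[\|u\|^2\ge\|u-\bar u\|^2=\tfrac12\|(\ell^{-2}-\partial_x^2)^{-1/2}(b\,\partial_xu)\|^2\ge\tfrac14\ell^2\|\mathsf P(b\,\partial_x\bar u)\|^2.\]
Since $\mathsf P(bF)=2^{-j-1}\phi$, we have $\|\ell R_\ell\partial_xF\|\gtrsim_\phi2^{-j}$ for large $j$. So the left-hand side of \eqref{eq:false} is at least a multiple of $4^{-j}\log n_j$, which tends to infinity, while $\|F\|\le\|\phi\|$.
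\end{proof}

\section{The Dirichlet problem above a Lipschitz graph}

In this section we add the following hypothesis.

\begin{assumption}\label{ass:dir}
We have $N=1$, and $a$ and $b$ do not depend on $x_d$. The domain is $D=\{(x',x_d):x_d>\psi(x')\}$, where $\psi:\R^{d-1}\to\R$ is Lipschitz.
\end{assumption}

Put $\lambda(x)=x_d-\psi(x')$, and identify $\partial D$ with $\R^{d-1}$. The cone with vertex $(t,x')$ is $\{(s,y):|s-t|^{1/2}+|y'-x'|<\lambda(y)\}$. We write $\cN u(t,x')$ for the essential supremum of $|u|$ over this cone, taken pathwise. Nontangential limits are essential limits in the cone as $\lambda\to0$. A solution with {\em zero initial value} is a solution on $\R\times D$ which vanishes for $t<0$. Boundary cubes $R\subseteq\R\times\R^{d-1}$, and the objects $\F_R$, $\D(R)$ and $dR$, are defined as before with $d-1$ in place of $d$.

\begin{theorem}\label{thm:dirichlet}
Suppose Assumptions \ref{ass:main} and \ref{ass:dir} hold. There is a $p_0<\infty$, depending only on $d,\kappa,K$ and $\|\nabla\psi\|_\infty$, with the following property. Let $p\in[p_0,\infty)$ and let $h\in L^p(\Omega\times\R_+\times\partial D)$ be progressively measurable. Then there is a unique solution $u$ with zero initial value such that $\cN u\in L^p(\Omega\times\R_+\times\partial D)$ and $u\to h$ nontangentially almost everywhere. It satisfies
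\begin{equation}\label{eq:main}
\E\int_0^\infty\!\!\int_{\partial D}(\cN u)^p+\E\int_0^\infty\!\!\int_D|u|^{p-2}|\nabla u|^2\lambda\le C\,\E\int_0^\infty\!\!\int_{\partial D}|h|^p,
\end{equation}
where $C$ depends only on $p$ and the parameters above.
\end{theorem}

\begin{theorem}\label{thm:cme}
Under the same assumptions, and with $C=C(d,\kappa,K,\|\nabla\psi\|_\infty)$, every bounded solution $u$ on $\R\times D$ satisfies, for all boundary cubes $R$,
\[\E\Big[\iint_{\{(t,x')\in R,\ 0<\lambda<\ell(R)\}}|\nabla u|^2\lambda\,dx\,dt\,\Big|\,\F_R\Big]\le C|R|\,\|u\|_\infty^2.\]
\end{theorem}

The map $x\mapsto(x',\lambda)$ has Jacobian one, and its derivative depends only on $x'$. It therefore preserves our assumptions, with new values of $\kappa$ and $K$. From now on $\psi=0$, $D=\R^d_+$ and $x=(x',\lambda)$.

We first construct a weight $\Lambda\eqsim\lambda$ which nearly solves the adjoint equation. Testing with it gives a local estimate for level sets of $u$ and a global estimate for $|u|^p$. For large $p$ the two combine into an a priori bound. Parabolic measure and Harnack's inequality are not used.

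\subsection{An adapted weight}
Let $\delta\le\frac19$ be a power of $3$, to be fixed below. The $k$-th {\em layer} is $\ell_k/\delta<\lambda<3\ell_k/\delta$. Cut it into $2/\delta$ intervals of length $\ell_k$. Let $\W$ be the set of cubes $Q=R\times J$ such that the middle third of $J$ is one of these intervals, for some $k$. Above each boundary cube $R$ there are $2/\delta$ such cubes, and $\ell(R)/(6\delta)<\lambda<2\ell(R)/\delta$ on each of them. The letter $R$ will always denote the base of $Q$. Put
\[\int_\W\Phi(Q)=3^{d+1}\int\sum_{J:\,R\times J\in\W}\Phi(R\times J)\,dR.\]
Then $\int_\W\one_{Q^\circ}=1$ and $\int_\W\ell(Q)\one_Q\lesssim\delta\lambda$ almost everywhere on $\R\times D$.

We call a progressively measurable $\sigma$ on $\R\times D$ a {\em Carleson function} if it is bounded and $\E[\int_P\int_0^{\ell(P)}|\sigma|^2\,d\lambda/\lambda\,|\,\F_P]\le C|P|$ for all boundary cubes $P$.

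\begin{proposition}\label{prop:weight}
There are a progressively measurable function $\Lambda$ and vector field $V$ on $\R\times D$, independent of $\delta$, such that $V_d-1$ is a Carleson function and
\[\Lambda\eqsim\lambda,\qquad|\nabla\Lambda|+\lambda|\partial_t\Lambda|+|V|\lesssim1,\qquad\partial_t\Lambda+\Div V=0.\]
The field $Z=a^T\nabla\Lambda-V$ can be written as $Z=\int_\W\one_{Q^\circ}Z_Q$, with $|Z_Q|\lesssim1$ uniformly in $\delta$, in such a way that the random variables
\[\gamma_Q^2=|Q|^{-1}\,\E\Big[\int_{Q^\circ}|\Pi_{Q^\circ}Z_Q|^2\,\Big|\,\F_Q\Big]\]
satisfy, for all boundary cubes $P$,
\begin{equation}\label{eq:packing}
\E\Big[\sum_{Q\in\W,\ R\in\D(P)}\gamma_Q^2|R|\,\Big|\,\F_P\Big]\le C_\delta|P|.
\end{equation}
\end{proposition}
\begin{proof}
{\em Step 1: The coarse-grained conormal field.}
Let $F=a^Te_d$. By Assumption \ref{ass:dir}, $c_{R\times J}$ does not depend on $J$, so $\bar c_k=\cA_kF$ is a function of $(t,\omega,x')$. Put
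\[\sigma_k=|\bar c_{k+1}-\bar c_k|+\ell_k|\nabla\bar c_k|+\ell_k^2|\partial_t\bar c_k|+(\kappa-\bar c_k\cdot e_d)_+.\]
By \eqref{eq:cbound} and the description of the derivatives in the proof of Corollary \ref{cor:cg}, $|\bar c_k|+\sigma_k\lesssim1$. We claim that for all boundary cubes $P$,
\begin{equation}\label{eq:sigma}
\E\Big[\sum_{\ell_k\le\ell(P)}\int_P\sigma_k^2\,\Big|\,\F_P\Big]\lesssim|P|.
\end{equation}
Lemma \ref{lem:test} gives $\kappa\le E_Q(F\cdot G_{e_d})=c_Q\cdot e_d+E_Q(r_Q\cdot G_{e_d})$. Hence
\[(\kappa-\bar c_k\cdot e_d)_+^2\lesssim\int\one_QE_Q|r_Q|^2\,d_kQ.\]
Let $A\in\F_P$ and $\tilde P=P\times(0,\ell(P))$. Let $S$ be the part after time $t_P$ of the cube whose central child is $\tilde P$. If $Q\subseteq S$, then replacing $F$ by $\one_A\one_SF$ multiplies $c_Q$ and $r_Q$ by $\one_A$. At points of $\tilde P$ with $t>t_P+\ell_k^2$, only such cubes enter the definition of $\sigma_k$. Corollary \ref{cor:cg} for $\one_A\one_SF$ therefore bounds the contribution of these points to $\E\one_A\sum_k\int_{\tilde P}\sigma_k^2$ by $C\P(A)|\tilde P|$. The remaining points have relative measure $\ell_k^2/\ell(P)^2$, which is summable in $k$. This proves \eqref{eq:sigma}.

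It follows that a function is Carleson if it is dominated by a multiple of the sum of those $\sigma_k$ for which $\ell_k/\lambda$ lies in a fixed compact subset of $(0,\infty)$.

{\em Step 2: The weight.}
The formulas below encode the integrations by parts of \cite{HL,KP}. Let $g_k=1/\max(\kappa,\bar c_k\cdot e_d)\eqsim1$, and let $q_k$ consist of the first $d-1$ components of $g_k\bar c_k$. Fix $0\le\vartheta\in C_c^\infty(-1,1)$ whose integer translates sum to one. For an integer $n\geq1$ put $\vartheta_k(\lambda)=n^{-1}\vartheta((k+\log_3\lambda)/n)$. Then $\sum_k\vartheta_k=1$ and $\sum_k|\lambda\vartheta_k'|\lesssim1/n$. Define $g=\sum_k\vartheta_kg_k$, $q=\sum_k\vartheta_kq_k$, and
\[\Lambda=\tfrac12\partial_\lambda(\lambda^2g),\qquad V=\big(\partial_\lambda(\lambda q),\ 1-\lambda\Div_{x'}q-\tfrac12\lambda^2\partial_tg\big).\]
Then $\partial_t\Lambda+\Div V=0$. We fix $n$ so large that $\Lambda=\lambda(g+\frac12\lambda\partial_\lambda g)\eqsim\lambda$. The other pointwise bounds follow from $\sigma_k\lesssim1$.

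The derivatives of the $\vartheta_k$ sum to zero, so $\lambda$-derivatives of $g$ and $q$ involve only the differences $g_{k+1}-g_k$ and $q_{k+1}-q_k$. By Step 1, the functions
\[\lambda\nabla g,\qquad\lambda^2\partial_tg,\qquad\nabla\Lambda-ge_d,\qquad V-(q,1)\]
are Carleson. The function equal to $(q,1)-g\bar c_k$ in the $k$-th layer is Carleson too, with a constant depending on $\delta$.

{\em Step 3: The decomposition.}
By Step 2, $Z=g(F-\bar c_k)+\sigma$ in the $k$-th layer, where $\sigma$ is a Carleson function and $|\sigma|\lesssim1$ uniformly in $\delta$. In that layer $\int_\W\one_{Q^\circ}c_{Q^\circ}=\bar c_k$. So we can take
\[Z_Q=g(F-c_{Q^\circ})+\sigma.\]
We have $\Pi_{Q^\circ}[(E_Qg)(F-c_{Q^\circ})]=(E_Qg)r_{Q^\circ}$. Comparing $g$ with its spatial mean at time $t_Q$ gives $E_Q|g-E_Qg|^2\lesssim E_Q(|\lambda\nabla g|^2+|\lambda^2\partial_tg|^2)$. Hence
\[\gamma_Q^2\lesssim E_Q\big(\one_{Q^\circ}|r_{Q^\circ}|^2\big)+E_Q\big(|\sigma|^2+|\lambda\nabla g|^2+|\lambda^2\partial_tg|^2\big).\]
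The second term satisfies \eqref{eq:packing} because the three functions are Carleson. The first term does not depend on $J$. It satisfies \eqref{eq:packing} by Theorem \ref{thm:cg}, applied to $\one_AF$ on $\tilde P$ for $A\in\F_P$.
\end{proof}

We record two consequences. Let $0\le z\le1$ and $\cL z=f$ on $\R\times D$, where $\nabla z\in L^2$ and $f\in L^1$ on all bounded sets. Apply Lemma \ref{lem:split} to $\one_Az$, where $Q\in\W$ and $A\in\F_Q$. Since $|Q|=\ell(Q)|R|$, we get for all $\tau>0$
\begin{equation}\label{eq:flux}
\Big|\E\one_A\int_{Q^\circ}Z_Q\cdot\nabla z\Big|\lesssim\E\one_A\Big[\tau\gamma_Q^2|R|+\ell(Q)\int_Q\big(\tau^{-1}|\nabla z|^2+|f|\big)\Big].
\end{equation}
Next let $I=(t_0,t_1)$, and let $\chi=\chi(x)\ge0$ be Lipschitz with bounded support in $\overline D$. Then
\begin{equation}\label{eq:green}
\begin{aligned}
-\E\int_{I\times D}\chi\Lambda f\le{}&\E\int_D\chi\Lambda z(t_0)+C\,\E\int_{I\times\partial D}\chi z\\
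&+\E\int_{I\times D}\big((zV-\Lambda a\nabla z)\cdot\nabla\chi-\chi Z\cdot\nabla z\big).
\end{aligned}
\end{equation}
To see this, suppose first that $\chi$ vanishes near $\partial D$. The function $\chi\Lambda$ is adapted and Lipschitz in $(t,x)$, so we can test the equation with it, and no covariation term arises. Use $\int z\chi\,\partial_t\Lambda\,dx=\int V\cdot\nabla(z\chi)\,dx$ and drop the term at time $t_1$. For general $\chi$, multiply by a cut-off vanishing for $\lambda<\eps$ and let $\eps\to0$. This produces the boundary term. The constants in \eqref{eq:flux} and \eqref{eq:green} do not depend on $\delta$.

\subsection{Local estimates}
All properties in Proposition \ref{prop:weight} are scale invariant, so we state the next lemma for a boundary cube $R=I\times B$ of side one. Fix $\eta_1\in C_c^\infty(B)$ with values in $[0,1]$, equal to one on a concentric cube of measure $\frac78$. (If $d=1$, take $\eta_1=1$.) For $M\ge1$ put
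\[\eta_2(\lambda)=\min\big\{1,\ M^{-1}\log_+\tfrac{3}{\delta\lambda}\big\},\qquad\eta=\one_I\eta_1\eta_2.\]

\begin{lemma}\label{lem:local}
There is a $\delta_0=\delta_0(d,\kappa,K)>0$ such that the following holds for $\delta\le\delta_0$. Let $z$ and $f$ be as above, $Q=R\times J\in\W$, $A\in\F_R$ and $\tau>0$. Then
\begin{multline*}
\E\one_A\Big[\fint_Q\eta_1^2z+\iint\eta^2\Lambda\big(-f-\tfrac12|f|-\tau^{-1}|\nabla z|^2\big)\Big]\\
\le\big(C_\delta M^{-1/2}+C_{\delta,M}\,\tau\big)\P(A)+C\,\E\one_A\int_Rz|_{\lambda=0}.
\end{multline*}
\end{lemma}
\begin{proof}
Apply \eqref{eq:green} to $\one_Az$ with $\chi=\eta_1^2\eta_2^2$. In this proof all integrals are understood under $\E\one_A$. Let $o=\lambda+\one_{\{{\rm dist}(t,\partial I)\le\lambda^2\}}$. Call a term {\em harmless} if it is bounded by $C_{\delta,M}\iint\eta\,o\,|\nabla z|$. The integral of $o^2/\lambda$ over $R\times(0,3/\delta)$ is finite. Hence the sum of the harmless terms below is at most
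\[\tfrac1{2\tau}\iint\eta^2\Lambda|\nabla z|^2+C_{\delta,M}\,\tau\,\P(A).\]

{\em The terms without $Z$.}
We have $\int(1+\lambda)\eta_2^2\,d\lambda\le C_\delta M^{-2}$ and $\int\lambda|\eta_2'|^2d\lambda=M^{-1}$. By the first bound, the initial term and the tangential part of $zV\cdot\nabla\chi$ contribute at most $C_\delta M^{-2}\P(A)$. By the second, and because $V_d-1$ is Carleson,
\[\int_{I\times D}zV_d\,\partial_\lambda\chi\le-\int_{I\times D}z|\partial_\lambda\chi|+C_\delta M^{-1/2}\P(A).\]
For $\lambda_0\in J$ we have
\[z(\cdot,\lambda_0)-\int z\,|(\eta_2^2)'|\,d\lambda=\int(\one_{\{\lambda<\lambda_0\}}-\eta_2^2)\,\partial_\lambda z\,d\lambda,\]
and $|\one_{\{\lambda<\lambda_0\}}-\eta_2^2|\le C_{\delta,M}\lambda\eta_2$. So $\int_{I\times D}z|\partial_\lambda\chi|$ equals $\fint_Q\eta_1^2z$ up to a harmless term. The term $\Lambda a\nabla z\cdot\nabla\chi$ is harmless as well.

{\em The term with $Z$.}
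For $Q'=R'\times J'\in\W$ let $\eta_{Q'}=\inf_{Q'}\eta$. On $Q'$ we have $\ell(Q')\le\lambda$, and hence $\eta^2-\eta_{Q'}^2\le C_{\delta,M}\,\eta\,o$. Up to a harmless term, $\iint\eta^2Z\cdot\nabla z$ is therefore equal to
\[\int_\W\eta_{Q'}^2\int_{(Q')^\circ}Z_{Q'}\cdot\nabla z.\]
If $\eta_{Q'}>0$, then $R'\subseteq R$ and so $A\in\F_{Q'}$. By \eqref{eq:flux}, the modulus of this expression is at most
\[C\tau\int_\W\one_{\{R'\subseteq R\}}\gamma_{Q'}^2|R'|+C\delta\iint\eta^2\Lambda\big(\tau^{-1}|\nabla z|^2+|f|\big).\]
For each boundary cube $P$, apply \eqref{eq:packing} to the maximal cubes of $\D(P)$ contained in $R$. Then \eqref{eq:avg2} bounds the first term by $C_\delta\tau\P(A)$. Choose $\delta_0$ with $C\delta_0\le\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cme}]
Let $|u|\le1$. Translating in $\lambda$ and using Fatou's lemma, we may assume that $\nabla u\in L^2$ on bounded sets. Take $z=u^2$. Then $-f-\frac12|f|=\fe(\nabla u)$ and $|\nabla z|^2\le4|\nabla u|^2$. Apply Lemma \ref{lem:local}, with $M=1$ and $\tau=8/\kappa$, to finitely many spatial translates of $R$.
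\end{proof}

Call a solution $u$ with zero initial value {\em regular} if $u,\nabla u\in L^2$ on all bounded subsets of $\R\times D$. Let $h$ be its trace. For $\eps\ge0$ put $U=e^{-\eps t}u$, so that $\cL U=-\eps U$. For $\rho>0$ define a random measure on $\R\times\partial D$ by
\[\fm_\rho(S)=\big|S\cap\{|h|>\rho/2\}\big|+\rho^{-2}\int_S\int_0^\infty\one_{\{|U|>\rho\}}|\nabla U|^2\lambda\,d\lambda\,dx'\,dt.\]
It is essential below that the second term involves only levels above $\rho$. We achieve this with Moser's logarithmic test function, which was used for SPDEs in \cite{DG}.

\begin{lemma}\label{lem:level}
Let $\delta\le\delta_0$, let $u$ be regular, and let $Q=R\times J\in\W$. On the event $\{E_Q\one_{\{|U|>\rho\}}>\frac12\}$ we have $|R|\le C_\delta\,\E[\fm_\rho(R)\,|\,\F_R]$.
\end{lemma}
\begin{proof}
We may assume $\rho=1$ and $\ell(R)=1$. Choose $M$, and then $\tau$, so that the coefficient of $\P(A)$ in Lemma \ref{lem:local} is at most $\frac18$. Let $L=2/(\kappa\tau)$. Take a smooth convex $\varphi$ which vanishes on $[0,\frac12]$ and has $\varphi(1)=1-e^{-L/2}$. On $[0,1]$ put $\beta=-L^{-1}\log(1-\varphi)$. Then $\beta''\ge L(\beta')^2$ on $[0,1]$ and $\beta(1)=\frac12$. Extend $\beta$ to a smooth nondecreasing function equal to one on $[2,\infty)$.

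Let $z=\beta(|U|)$ and $f=\cL z$. By \eqref{eq:chain}, $-f\ge\beta''(|U|)\fe(\nabla U)$. Since $s-\frac12|s|$ is increasing in $s$,
\[-f-\tfrac12|f|-\tau^{-1}|\nabla z|^2\ge-C_\delta\one_{\{|U|>1\}}|\nabla U|^2.\]
Also $z|_{\lambda=0}\le\one_{\{|h|>1/2\}}$. On the given event, $E_Q(\eta_1^2z)\ge\frac12(\frac12-\frac18)=\frac3{16}$. For each $A\in\F_R$ contained in it, Lemma \ref{lem:local} gives $\frac1{16}\P(A)\le C_\delta\E\one_A\fm_1(R)$.
\end{proof}

\subsection{A priori estimates}
Let $p\ge4$, and put
\[w=|U|^p,\qquad\mu=p(p-1)|U|^{p-2}\fe(\nabla U)+p\eps w,\qquad\cE=\E\iint\lambda\mu.\]
Formally $\cL w=-\mu$. We have $|\nabla w|^2\lesssim w\mu$, uniformly in $p$.

\begin{proposition}\label{prop:apriori}
There is a $p_0=p_0(d,\kappa,K)$ such that the following holds for $p\ge p_0$ and every regular solution $u$ with trace $h\in L^p$.
\begin{enumerate}[(i)]
\item If $\eps>0$ and $\E\iint(1+\lambda)\mu<\infty$, then $\cE\le C_p\|h\|_p^p$.
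\item If $\eps=0$ and $u$ is bounded, then $\|\cN u\|_p^p\le C_p(\|h\|_p^p+\cE)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume $\cE<\infty$. Constants without the subscript $p$ do not depend on $p$, and none depends on $\eps$.

{\em Step 1: Active cubes.}
Fix a smooth nondecreasing $\zeta$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. For $s>0$ let $z_s=\zeta(w/s)$ and $\mu_s=s^{-1}\mu\one_{\{s/2\le w\le2s\}}$. By \eqref{eq:chain},
\[-\cL z_s=s^{-1}\zeta'(w/s)\mu+s^{-2}\zeta''(w/s)\fe(\nabla w).\]
Hence $|\nabla z|^2+|\cL z|\lesssim\mu_s$ for $z=z_s$ and for $z=z_{s/2}$. Since $\int\zeta''=0$, we also have
\begin{equation}\label{eq:layers}
-\int_0^\infty\cL z_s\,ds=c_\zeta\mu,\qquad\int_0^\infty\mu_s\,ds\lesssim\mu,\qquad\int_0^\infty z_s\,ds\le w,
\end{equation}
with $c_\zeta>0$.

We say that $Q\in\W$ is {\em $s$-active} on the event $A_{Q,s}=\{E_Qz_{s/2}>\frac12\}\in\F_Q$. Off this event, $\one_{\{w\ge s\}}\le2|z_{s/2}-E_Qz_{s/2}|$ on $Q$. By \eqref{eq:poincare},
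\begin{equation}\label{eq:inactive}
\E\one_{A_{Q,s}^c}\big|Q\cap\{w\ge s\}\big|\lesssim\ell(Q)^2\,\E\int_Q\mu_s.
\end{equation}
Call a boundary cube $s$-active if some cube of $\W$ above it is. Given $P$ and $R\in\D(P)$, let $A_{R,s}^*$ be the event that $R$ is a maximal $s$-active cube in $\D(P)$. This event belongs to $\F_R$, since the ancestors of $R$ start no later than $R$. Let $\rho(s)=(s/2)^{1/p}$, so that $z_{s/2}\le\one_{\{|U|>\rho(s)\}}$. Maximal cubes are disjoint, so Lemma \ref{lem:level} gives
\begin{equation}\label{eq:weak}
\sum_{R\in\D(P)}\P(A^*_{R,s})|R|\le C_\delta\,\E\fm_{\rho(s)}(P).
\end{equation}
Let $m(s)=\E\fm_{\rho(s)}(\R\times\partial D)$. Apply \eqref{eq:packing} to each maximal cube, and then \eqref{eq:weak} and \eqref{eq:avg2}. This gives
\begin{equation}\label{eq:active}
\int_\W\E\one_{A_{Q,s}}\gamma_Q^2|R|\le C_\delta\,m(s).
\end{equation}
Substituting $s=2\rho^p$, we find
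\begin{equation}\label{eq:gain}
\begin{aligned}
\int_0^\infty m(s)\,ds&=2^{p+1}\|h\|_p^p+\frac{2p}{p-2}\,\E\iint\lambda|U|^{p-2}|\nabla U|^2\\
&\le2^{p+1}\|h\|_p^p+Cp^{-2}\cE.
\end{aligned}
\end{equation}

{\em Step 2: Proof of (i).}
Here $w+|\nabla w|\lesssim_\eps\mu$, so $z_s$, $\nabla z_s$ and $\cL z_s$ are integrable against $1+\lambda$. In \eqref{eq:green} take $t_0=0$, and let $t_1\to\infty$ and $\chi\uparrow1$ with $\|\nabla\chi\|_\infty\to0$. We obtain
\[-\E\iint\Lambda\cL z_s\le C\,\E\int_{\R\times\partial D}z_s+\int_\W\Big|\E\int_{Q^\circ}Z_Q\cdot\nabla z_s\Big|.\]
On $A_{Q,s}$ we use \eqref{eq:flux} with $\tau=1$. On its complement we use that $|Z_Q|\lesssim1$ and that $\nabla z_s$ is supported in $\{w\ge s\}$, together with the Cauchy--Schwarz inequality and \eqref{eq:inactive}. The result is
\[\Big|\E\int_{Q^\circ}Z_Q\cdot\nabla z_s\Big|\lesssim\E\one_{A_{Q,s}}\gamma_Q^2|R|+\ell(Q)\,\E\int_Q\mu_s.\]
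Integrate over $\W$ and over $s$. By \eqref{eq:layers}, \eqref{eq:active} and \eqref{eq:gain},
\[\cE\le C_\delta2^p\|h\|_p^p+\big(C\delta+C_\delta\,p^{-2}\big)\cE,\]
where $C$ does not depend on $\delta$. We now fix $\delta\le\delta_0$ with $C\delta\le\frac14$, and then $p_0\geq4$ with $C_\delta p_0^{-2}\le\frac14$. This proves (i). From here on constants may depend on this $\delta$.

{\em Step 3: Proof of (ii).}
The events $A_{Q,s}$ decrease with $s$. So there is a bounded $\F_Q$-measurable $s_Q\geq0$ such that $Q$ is $s$-active for $s<s_Q$ and not for $s>s_Q$. Put $S_Q=\esup_{Q^\circ}(w-s_Q)_+$. Then
\begin{equation}\label{eq:wsplit}
w\le\int_\W S_Q\one_{Q^\circ}+\int_\W s_Q\one_{Q^\circ}.
\end{equation}
A cone meets $Q$ only if its vertex is within parabolic distance $C\ell(R)$ of $R$. By Lemma \ref{lem:sup} and \eqref{eq:inactive},
\[\E S_Q\lesssim\int_0^\infty\E\one_{A^c_{Q,s}}\fint_Q\one_{\{w>s\}}\,ds\lesssim\ell(Q)^2\,\E\fint_Q\mu.\]
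So the nontangential maximal function of the first term in \eqref{eq:wsplit} has $L^1$ norm at most $C\int_\W|R|\,\E S_Q\lesssim\cE$.

For the second term, by monotone convergence, we may keep only the cubes of generation at least $k$. The term is then $3^{d+1}$ times an average of functions $v=\sum s_Q\one_{Q^\circ}$. The average is over the translates of a tiling of the boundary by cubes $P$ of generation $k$, and the sum is over the $Q\in\W$ whose base descends from one of these $P$. In each sum the cubes $Q^\circ$ are disjoint. Hence $\{\cN v>s\}$ is covered by fixed dilates of the maximal $s$-active boundary cubes. By \eqref{eq:weak}, $\E|\{\cN v>s\}|\lesssim m(s)$. Now \eqref{eq:gain} gives (ii).
\end{proof}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:dirichlet}]
{\em Step 1: Integrability away from the boundary.}
Let $u$ be a solution with zero initial value, let $\eps>0$, and suppose that $\E\iint we^{-\sigma\lambda}<\infty$ for all $\sigma>0$. We claim that
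\begin{equation}\label{eq:finite}
\E\iint_{\{\lambda>\lambda_0\}}(1+\lambda)\mu<\infty\quad\text{for all }\lambda_0>0.
\end{equation}
Apply \eqref{eq:chain} with $\beta_n''(s)=\min\{n,p(p-1)|s|^{p-2}\}$ and $\beta_n(0)=\beta_n'(0)=0$, noting that $(\beta_n')^2\le2\beta_n\beta_n''$. Test with $\phi^2$, where $\phi\in C_c^\infty(D)$, and let $n\to\infty$. This gives
\[\E\iint\mu\phi^2\le C\,\E\iint w|\nabla\phi|^2.\]
By approximation we may take $\phi=\theta(\lambda)(\lambda_1+\lambda)^{1/2}e^{-\sigma\lambda}$, where $\theta$ is smooth, vanishes near $0$, and equals one for $\lambda>\lambda_0$. If $\lambda_1$ is large and $\sigma$ is small, then $C|\nabla\phi|^2\le\frac\eps2\phi^2$ for $\lambda>\lambda_0$. Since $\mu\ge\eps w$, this part can be absorbed. Letting $\sigma\to0$ proves \eqref{eq:finite}.

{\em Step 2: Simple data.}
Let $h=\sum_i\one_{A_i}h_i$ be a finite sum, with $t_i\ge0$, $A_i\in\F_{t_i}$ and $h_i\in C_c^\infty((t_i,\infty)\times\R^{d-1})$. Let $\tilde h$ be the product of $h$ with a smooth compactly supported function of $\lambda$ equal to one on $[0,1]$. Solving \eqref{eq:var} for $u-\tilde h$ in $H^1_0(D)$, we obtain a regular solution $u$ with trace $h$. The energy identity gives $\sup_t\E\int|u(t)|^2dx+\|\nabla u\|^2<\infty$, and the maximum principle gives $|u|\le\|h\|_\infty$.

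For $\eps>0$ it follows that $w$ and $\mu$ are integrable. By \eqref{eq:finite}, Proposition \ref{prop:apriori}(i) applies. Let $\eps\to0$ and use part (ii) to get \eqref{eq:main}.

For $Q\in\W$ let $\xi_Q$ be the value of $h$ at a corner of $R$ at time $t_Q$. Since $h$ is Lipschitz with bounded support, Lemma \ref{lem:sup} and Hardy's inequality give
\[\int_\W\one_{\{\ell(Q)\le\delta/2\}}|R|\;\E\esup_{Q^\circ}|u-\xi_Q|^2\lesssim\E\iint_{\{\lambda<1\}}\frac{|u-h|^2}\lambda+C_h<\infty.\]
So for almost every $(\omega,t,x')$, the integral of $\esup_{Q^\circ}|u-\xi_Q|^2$ over the cubes of side at most $r$ which meet the cone at $(t,x')$ tends to zero as $r\to0$. Since $\int_\W\one_{Q^\circ}=1$ and $h$ is continuous, $u\to h$ nontangentially almost everywhere.

{\em Step 3: General data.}
Simple data are dense in $L^p(\R_+\times\partial D)$. Let $h_n\to h$, with solutions $u_n$. By \eqref{eq:main} and linearity there is a $u$ with $\cN(u_n-u)\to0$ in $L^p$. The Caccioppoli inequality shows that $\nabla u_n\to\nabla u$ in $L^2_{\rm loc}$. Hence $u$ is a solution with zero initial value, and Fatou's lemma gives \eqref{eq:main}. The nontangential upper limit of $|u-h|$ is at most $\cN(u-u_n)+|h_n-h|$ for each $n$. It therefore vanishes almost everywhere.

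{\em Step 4: Uniqueness.}
Let $u$ be a solution with zero initial value, $\cN u\in L^p$, and nontangential limit zero. For almost every $\lambda$ we have $|u(\cdot,\lambda)|\le\cN u$, so Step 1 applies for all $\eps>0$. By dominated convergence there are $\lambda_n\to0$ with $\|u(\cdot,\lambda_n)\|_p\to0$. The translates $u(\cdot,\cdot+\lambda_n)$ are regular solutions. By \eqref{eq:finite} and Proposition \ref{prop:apriori}(i),
\[\E\iint(\lambda-\lambda_n)_+\,\mu\le C_p\|u(\cdot,\lambda_n)\|_p^p\to0.\]
Thus $\mu=0$. Since $\mu\ge\eps|U|^p$, we conclude that $u=0$.
\end{proof}

\begin{remark}
The need for large $p$ comes only from the factor $p^{-2}$ in \eqref{eq:gain}. Transversal independence is used in Proposition \ref{prop:weight} and to translate solutions in $\lambda$. Proposition \ref{prop:apriori} therefore holds for any scalar equation satisfying Assumption \ref{ass:main} for which a weight as in Proposition \ref{prop:weight} exists.
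\end{remark}

\end{document}
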